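# Rippling and smooth isometric embeddings in dimension $n(n+1)/2+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension $n\ge16$ has a smooth isometric embedding in $\mathbb R^{n(n+1)/2+1}$. This determines the least dimension in Nash's embedding theorem, for such manifolds, to within one.

**AMS Classification.** 53C42; 57R40, 57R42

**Keywords.** Isometric embedding, rippling, second fundamental form, stretching lemma

## 1 Introduction

Rourke and Sanderson [14] ripple a submanifold at smaller and smaller scales, one direction at a time, and so make it follow a homotopy of tangential data. Here that idea is used one derivative higher. We ripple an isometric immersion, together with a hypersurface in its source, so that along the hypersurface the second fundamental form follows a given homotopy. This gives the "stretching lemma" below, and from it the following theorem.

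**Embedding Theorem.** *Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge16$ and let $q=n(n+1)/2+1$. Then every strictly short map $M\to\mathbb R^q$ is a uniform limit of smooth isometric embeddings.*

A map $f$ is *strictly short* if $g-df\cdot df$ is positive definite; a constant map is an example. Nash's original dimension [12] was lowered by Gromov [4] to $(n+2)(n+3)/2$ and by Günther [7] to $\max\{n(n+5)/2,\ n(n+3)/2+5\}$. No dimension below $n(n+1)/2$ works for all metrics [6; Appendix 1]. The problem of closing this gap is discussed in [5]. Closed surfaces have recently been immersed isometrically in $\mathbb R^4$ [13]. **The present paper does not settle the dimensions $3\le n\le15$.**

Everything is $C^\infty$, and $M$ is closed of dimension $n\ge2$. Put
$$s=n(n+1)/2,\qquad p=s-n,\qquad q=s+1.$$
Products of differentials are symmetric products. The normal spaces of an immersion $u\colon M\to\mathbb R^q$ have dimension $p+1$, and $\mathrm{II}_u$ denotes the second fundamental form.

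A *form* is a linear map $F\colon S^2T\to E$, where $T$ is a tangent space of $M$ and $E$ is Euclidean of dimension $p+1$. Its *curvature* is
$$R(F)_{ijkl}=F_{ik}\cdot F_{jl}-F_{il}\cdot F_{jk},$$
and $F$ is *flat* if $R(F)=0$. By Gauss's equation, $R(\mathrm{II}_u)$ is the curvature of the induced metric.

A covector $\xi\ne0$ is *good* for $F$ if $F$ is injective on the $p$-dimensional space $S^2\ker\xi$. We then write $b(F,\xi)$ for the unit vector orthogonal to the image, with the sign chosen continuously in each chart. A form is *regular* if it has a good covector, in which case good covectors are dense. An immersion $u$ is *regular* if $\mathrm{II}_u$ is regular everywhere.

An *anchor* for $u$ is a homotopy $F_t$, $0\le t\le1$, of fields of regular forms with values in the normal bundle, such that
$$F_1=\mathrm{II}_u,\qquad R(F_t)=m(t)R(\mathrm{II}_u).$$
Here $m$ is continuous, $m(0)=0$, and $m(t)>0$ for $t>0$. An immersion with an anchor is *anchored*.

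**Stretching lemma.** *Let $g_-\le g_+$ be metrics on $M$, let $B$ be a closed ball in a chart, and let $\phi\neq0$ be a linear function in that chart. There are a positive definite tensor $h$ on $B$, as close as we wish to $d\phi^2$, and a number $a_0>0$ with the following property.*

*Suppose that $u\colon M\to\mathbb R^q$ is anchored and induces $g$. Suppose that $a$ is a function supported in the interior of $B$, with $0\le a\le a_0$ and $g_-\le g\le g+a^2h\le g_+$. Then $u$ is a uniform limit of anchored immersions inducing $g+a^2h$.*

**Addenda.**

(1) If $u$ is an embedding, the new maps can be taken to be embeddings.

(2) The lemma holds for all $n\ge2$. The hypothesis $n\ge16$ is used only in Section 5, to find the first anchored map.

The essential point is that $h$ and $a_0$ do not depend on $u$, so that finitely many applications suffice. Sections 2 and 3 supply the algebra and the analysis, and Section 4 proves the lemma.

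## 2 Moving forms

**Lifting lemma.** *Fix $\xi$. On the set of forms for which $\xi$ is good, $R$ is a submersion onto the space of algebraic curvature tensors. It is a Serre fibration with connected fibres.*

**Proof.** Take $\xi=dx_n$, and let $a,b,c,d<n$. Following Janet [8], we build a form with given curvature $R$ in four stages.

First choose the Gram matrix $F_{ab}\cdot F_{cd}$. It is determined by $R$ up to a totally symmetric tensor, and it must be positive definite. The choices form an open convex set. This set is non-empty, since we may add a large multiple of the average of $\eta^4$ over unit covectors $\eta$.

Second, choose vectors $F_{ab}$ with this Gram matrix. They range over the connected Stiefel manifold of $p$-frames in $E$.

Third, solve the linear equations $F_{nb}\cdot F_{ac}-F_{nc}\cdot F_{ab}=R_{nabc}$. This is possible because the $F_{ab}$ are independent and $R$ satisfies the Bianchi identity.

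Last, solve $F_{nn}\cdot F_{ab}=R_{nanb}+F_{na}\cdot F_{nb}$.

Each stage is a submersion and a fibration with connected fibres. ∎

Two consequences will be used freely. First, a compact family of regular forms can be adjusted slightly to follow any small change in its curvature. In particular, an anchor can be adjusted to follow a $C^2$-small change of the immersion. Second, the flat regular forms at a point make up a connected set. Indeed, those for which $\xi$ is good are connected, and each of them has all nearby covectors good as well.

Let $F$ be a field of regular forms on $M$. A *move* replaces $F$ by
$$F+c\,b(F,d\phi)\,d\phi^2 .$$
Here $\phi$ is a linear function in a chart, and $c$ is a function with compact support in the part of that chart where $d\phi$ is good. Since $b\cdot F$ is divisible by $d\phi$, a move does not change the curvature. It does not change $F$ on $\ker d\phi$, so the result is regular and the move with coefficient $-c$ undoes it.

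**Moving lemma.** *If two fields of forms are homotopic through regular fields with a fixed curvature, then they are related by finitely many moves.*

**Proof.** Call $F$ *controllable* if the complex covectors $\xi$ for which $F$ fails to be injective on $S^2\ker\xi$ form a set of codimension at least two. This is an open condition.

*Step 1. If $F$ is controllable, the tensors $b(F,\xi)\xi^2$, with $\xi$ good, span the kernel of $dR$ at $F$.*

Consider the $s\times(s+1)$ polynomial matrix
$$\mathcal L(\xi)\colon T^*\oplus E\to S^2T^*,\qquad (X,\nu)\mapsto \xi X-\nu\cdot F.$$
It is onto exactly when $\xi$ is good, so its maximal minors have no common factor. With signs, these minors form a vector $(X(\xi),\nu(\xi))$ in its kernel. The component $\nu(\xi)$ is homogeneous of degree $n$, and is parallel to $b(F,\xi)$ for good $\xi$.

The Hilbert–Burch theorem [2; 20.15] says that, when the maximal minors of such a matrix are coprime, its rows generate all relations among the minors. Take graded duals. It follows that every polynomial solution of $\mathcal L(\partial)(X,\nu)=0$ has $\nu=\nu(\partial)f$ for some polynomial $f$.

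Now let $G\in\ker dR$ and put $\nu=\frac12G(x,x)$. The linearised curvature of the tensor field $\nu\cdot F$ is a multiple of $dR(G)$, so it vanishes. By Saint-Venant's criterion, $\nu\cdot F$ is the symmetrised derivative of a polynomial field $X$. Hence $\nu=\nu(\partial)f$, with $f$ homogeneous of degree $n+2$. Write $f$ as a combination of powers $\xi(x)^{n+2}$ with $\xi$ good, and differentiate $\nu$ twice. This expresses $G$ as required.

*Step 2. At a single point, any regular form $F$ can be made controllable by moves.*

Choose generic covectors $\xi_1,\dots,\xi_{p+1}$. For each $k$, the squares $\xi_j^2$ with $j<k$ are independent on $\ker\xi_k$. Moreover $\sum b_j\xi_j^2$ is controllable for any orthonormal basis $b_j$. To see this, fix $\xi$. It fails to be good only if some $A\in\mathbb P(S^2\ker\xi)$ has $A(\xi_j,\xi_j)=0$ for all $j$. That is $p+1$ conditions with $p-1$ parameters, so it has codimension at least two among the tuples $(\xi_j)$. For a generic tuple it therefore has codimension at least two in $\xi$.

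Fix a large $\lambda$. Make $p+1$ moves with coefficient $\lambda$, perturbing each $\xi_k$ slightly so that it is good when its turn comes. The result is $F+\lambda\sum b_j\xi_j^2$.

For $j<k$, take $A\in S^2\ker\xi_k$ with $A(\xi_i,\xi_i)=\delta_{ij}$ for all $i<k$. Then $b_k$ is orthogonal to $F(A)+\lambda b_j$, so $b_k\cdot b_j=O(1/\lambda)$. After division by $\lambda$, the result is therefore close to a compact set of controllable forms.

*Step 3. Passing to fields.*

Take a point $x$ and a regular form at $x$. Perform the moves of Step 2. Then perform moves with small coefficients $c_1,\dots,c_d$, in directions which give a basis of $\ker dR$. Then undo the moves of Step 2. Near the given point and form, $(c_1,\dots,c_d)$ are coordinates on the level set of $R$.

So suppose that two fields with the same curvature are close to this form over a small ball about $x$, and agree off a compact subset of the ball. The difference between them determines compactly supported functions $c_i$. Cut off the moves of Step 2 by nested bump functions, equal to $1$ on the supports of the $c_i$. The resulting sequence of moves carries one field to the other.

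Finally let $F'$ be $C^0$-close to $F$, with the same curvature. Interpolate by a partition of unity, one small ball at a time, retracting onto the level sets of $R$. This relates $F$ to $F'$ by changes of the kind just treated. So the equivalence classes under moves are open, and the lemma follows. ∎

## 3 Removing small errors

Our maps have too few dimensions to be free, so Nash's perturbation theorem does not apply. We remove errors by adding smaller ripples. Their amplitudes are adjusted by an iteration which goes back to Källén [9].

Fix a metric $H$ on $M$, with connection $\nabla$. Given $N\ge1$, put $\|f\|_r=\max_{i\le r}\sup N^{-i}|\nabla^if|$.

A *bound* $\mathcal B$ consists of a constant $C$ and a compact set of triples $(x,\iota,F)$. In such a triple, $\iota\colon T_xM\to\mathbb R^q$ is injective and $F$ is a regular form with values normal to $\iota$. Let $\rho$ be a function with $1/N\le\rho\le1$. We say that $u$ *obeys* $\mathcal B$ on a set $W$ if, throughout $W$, the triple $(x,du,\mathrm{II}_u/(N\rho))$ lies in the compact set and
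$$|\nabla^i\rho|\le CN^i\rho,\qquad |\nabla^{i+2}u|\le CN^{i+1}\rho\qquad(i\le r).$$

**Correction lemma.** *Given $k\ge2$, there is an $r$ such that the following hold for every bound $\mathcal B$ and all $\delta>0$ sufficiently small in terms of $\mathcal B$.*

(a) *Suppose that $u$ obeys $\mathcal B$ on $M$, for some $N$ and $\rho$, and that*
$$g-du\cdot du=\rho^2(\delta^2H+e),\qquad\|e\|_r\le\delta^3.$$
*Then $g$ is induced by a smooth map $u'$ with $|\nabla^i(u'-u)|\le\delta^{1/2}\rho N^{i-1}$ for $i\le k$.*

(b) *Let $W_0$ be a compact subset of an open set $W$, let $\mathcal B'$ be any other bound, and let $\varepsilon>0$. There is a function $\kappa$ on $M$, equal to $\delta^2$ on $W_0$, with the following property for all large $N$. Suppose that $u$ obeys $\mathcal B$ on $W$ and $\mathcal B'$ on $M$, and that*
$$g-du\cdot du=\rho^2(\kappa H+e),\qquad \|e\|_r\le\delta^3,$$
*with $e$ supported in $W_0$. Then the conclusion of* (a) *holds, and off $W$ it holds with $\varepsilon$ in place of $\delta^{1/2}$.*

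In (b), the permitted size of $\delta$ does not depend on $\mathcal B'$. This is what will make $a_0$ independent of $u$.

**Proof.** Multiply all lengths by $N$. This removes $N$ from the hypotheses. Since $\rho\ge1/N$, covariant and coordinate derivatives are interchangeable in the estimates.

Fix a compact neighbourhood $\mathcal C$ of the given set of triples, consisting of regular ones. Near any triple we can choose $s$ linear functions in a chart, with good differentials, whose squares form a basis in which $H$ has positive coefficients. Using a partition of unity on $\mathcal C$ whose squares sum to $1$, we obtain finitely many functions $\phi_j$. Every tensor $h$ near $H$ then has a decomposition
$$h=\tfrac12\sum a_j^2\,d\phi_j^2.\tag{1}$$
Here $a_j$ depends smoothly on $h$ and on the triple, and vanishes off a compact set of triples for which $d\phi_j$ is good. Multiply the $\phi_j$ by rapidly increasing constants. Then $d\phi_i\pm d\phi_j$, for $i\ne j$, is also good on the intersection of the two compact sets.

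**The iteration.** Put $l=540k$, $\delta_0=\delta$, $\delta_{m+1}=\delta_m^{1.2}$ and $\mu_0=1$. We construct maps $u_m$, with triples in $\mathcal C$, such that
$$g-du_m\cdot du_m=\rho^2(\delta_m^2H+e_m),$$
$$|\nabla^ie_m|\le\delta_m^{2.1}\mu_m^i,\qquad|\nabla^{i+2}u_m|\le2C\rho\mu_m^i\qquad(i\le l).\tag{2}$$
At step $m$ put
$$\tau=\delta_m^{-3/l},\qquad \ell=\mu_m\tau,\qquad\lambda=\mu_m\tau^2,\qquad\mu_{m+1}=\mu_m\tau^3.$$
Inductively $\mu_m\le\delta_m^{-45/l}$, so $\lambda\le\delta_m^{-1/(10k)}$.

Let $v$ and $\bar e$ be obtained from $u_m$ and $e_m$ by convolution in charts at scale $1/\ell$, using a compactly supported kernel with $l+2$ vanishing moments. Then
$$|\nabla^i(u_m-v)|\lesssim\rho\tau^{-l}\ell^{i-2}\quad(i\le l+2),\qquad|\nabla^i(e_m-\bar e)|\lesssim\tau^{-l}\ell^i\quad(i\le l).\tag{3}$$
Write $f=O(t)$ if $|\nabla^if|\le C_it\ell^i$ for as many $i$ as we need. The number $r\geq l$ is chosen to cover the finitely many derivatives of $\rho$ which occur. Thus $\nabla^2v=O(\rho)$ and $\bar e=O(\delta_m^{2.1})$.

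Put $Lw=2\,dv\cdot dw$. Let $Y=\rho\nu+\rho^2\lambda^{-1}X^\sharp$, where $\nu$ is normal to $v$ and $X^\sharp$ is the tangent field dual to a 1-form $X$. Then
$$L(Ye^{i\lambda\phi})=\rho^2e^{i\lambda\phi}\big(2i\,d\phi\,X-2\nu\cdot\mathrm{II}_v/\rho+\lambda^{-1}DX\big),$$
where $D$ is a first order operator with coefficients $O(1)$.

Where $d\phi$ is good, the first two terms define a surjective linear map of $(X,\nu)$. Its kernel contains a vector with $\nu=b$. The third term is smaller by a factor $O(1/\tau)$. So $l$ terms of a Neumann series give two results, without enlarging supports.

(i) For $h=O(t)$ there is $Y=O(\rho t)$ with $L(Ye^{i\lambda\phi})=\rho^2e^{i\lambda\phi}(h+O(t\tau^{-l}))$.

(ii) For a function $a=O(1)$ there is $Y(a)=\rho(ab+O(1/\tau))$, linear in $a$, with $L(Y(a)e^{i\lambda\phi})=e^{i\lambda\phi}O(\rho^2\tau^{-l})$.

Using (ii), put
$$w_1=\delta_m\lambda^{-1}\sum_j\mathrm{Re}\,\big(Y_j(a_j)e^{i\lambda\phi_j}\big).$$
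The non-oscillating part of $dw_1\cdot dw_1$ is $\rho^2\delta_m^2\big(\frac12\sum a_j^2d\phi_j^2+\mathcal E(a)\big)$. Here $\mathcal E(a)=O(1/\tau)$, and changing $a$ by $O(t)$ changes $\mathcal E(a)$ by $O(t/\tau)$. Apply (1) repeatedly, each time subtracting the previous value of $\mathcal E$ from the target. After $l$ repetitions the non-oscillating part is
$$\rho^2\big((\delta_m^2-\delta_{m+1}^2)H+\bar e+O(\tau^{-l})\big).$$

The other terms of $dw_1\cdot dw_1$ have amplitude $O(\rho^2\delta_m^2)$ and phases $\pm2\phi_j$ or $\pm\phi_i\pm\phi_j$, all of which are good. By (i) they are cancelled, up to $O(\rho^2\tau^{-l})$, by $Lw_2$ for a real field $w_2$ of amplitude $O(\rho\delta_m^2)$. Put $w=w_1+w_2$ and $u_{m+1}=u_m+w$. Then
$$|\nabla^iw|\le C_i\rho\delta_m\lambda^{i-1}.\tag{4}$$

The new error comes from (3), from the remainders of order $\tau^{-l}=\delta_m^3$, and from $2dw_1\cdot dw_2+dw_2\cdot dw_2$. Hence $|\nabla^ie_{m+1}|\lesssim\delta_m^3\lambda^{i+1}\le\delta_m^{2.9}\lambda^i$ for $i\le l$. Since $\delta_{m+1}^{2.1}=\delta_m^{2.52}$, this gives the first inequality of (2).

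For $i\le k$, the right side of (4) is at most $C_i\rho\delta_m^{0.9}$. Summing (4) therefore keeps the triples in $\mathcal C$, gives the second inequality of (2), and gives the estimate in (a).

**Smoothness.** With $l$ fixed, (2) also holds for $i=l+1$ once $m$ is large. For $u_m$ this follows by summing (4). For $e_m$, the defining equation and (4) give $|\nabla^{l+1}e_m|\le C'\lambda^{l+1}$. Here $\lambda$ is the frequency of step $m-1$, and $C'$ is independent of $m$. This suffices, because $\mu_m^{l+1}\ge\delta_{m-1}^{-3}\lambda^{l+1}$.

We may therefore raise $l$ by one infinitely often. Each time we wait until the new constants are absorbed by small powers of $\delta_m$. Then $\log\mu_m/\log(1/\delta_m)\to0$, and (4) shows that $u_m$ converges in every $C^i$. This proves (a).

**The local version.** Choose $m_0$ so large that $\delta_{m_0}$ is small enough for the iteration with both bounds, and $\delta_{m_0}^{1/2}<\varepsilon$. For $m<m_0$ choose bump functions $\chi_m$ supported in $W$. We require $\chi_0=1$ near $W_0$ and $\chi_{m+1}=1$ near the support of $\chi_m$. For $m\ge m_0$ put $\chi_m=1$. Define
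$$\kappa=\sum_m(\delta_m^2-\delta_{m+1}^2)\chi_m^2.$$

For $m<m_0$, construct $w_1$ and $w_2$ on $W$ as before, and add $\chi_mw_1+\chi_m^2w_2$. This uses up the $m$th term of $\kappa$. It also removes $\bar e$, whose support lies in $\{\chi_m=1\}$ when $N$ is large.

The derivatives of $\chi_m$ are $O(1/N)$ in the rescaled metric. The tangential parts of $w_1$ and $w_2$ carry a factor $\rho^2$. So the cut-off adds only $O(1/N)$ to $e_{m+1}$, which is negligible for large $N$. Also $e_{m+1}$ is supported in the support of $\chi_m$. After $m_0$ steps the iteration continues on all of $M$, using $\mathcal B'$. ∎

**Addendum.** *If $u$ is regular and induces $g$, and $g_N\to g$ in $C^\infty$, then $g_N$ is induced, for large $N$, by maps $u_N$ converging to $u$ in $C^\infty$.*

To see this, apply (a) to $(1-\delta^2)^{1/2}u$, with $H=g$ and with scale and weight both equal to $1$. Then let $k\to\infty$ and $\delta\to0$ slowly.

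## 4 The proof of the stretching lemma

The plan is to cover the ball with a standard pattern of ripples, so strong that the old second fundamental form is negligible. In such a pattern the metric can be stretched by a fixed amount. The difficulty is to phase the pattern out. We know how to do this only where the second fundamental form is close to one particular constant form. So we first arrange that it is close to this form along a rippled copy of $\partial B$.

The normal bundles of $C^1$-close maps will be identified by rotations close to the identity.

**Ripple lemma.** *Let $u$ be regular and let $\phi$ be a linear function in a chart. Let $\beta(x,\theta)$ be periodic in $\theta$ with mean zero, and let it vanish for $x$ outside a compact set on which $d\phi$ is good. Given $\varepsilon>0$, for large $N$ there is a regular map $u'$ inducing the same metric as $u$, which is $\varepsilon$-close to $u$ in $C^1$ and satisfies*
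$$\big|\mathrm{II}_{u'}-\mathrm{II}_u-\beta(x,N\phi)\,b(\mathrm{II}_u,d\phi)\,d\phi^2\big|<\varepsilon.$$

**Proof.** Let $g$ be the metric induced by $u$. Choose $P$ of mean zero with $P_{\theta\theta}=\beta$, and write $\langle\ \rangle$ for the mean in $\theta$. Fix a small $\delta$. By the last addendum there are maps $u_N\to u$ inducing $g-N^{-2}(\langle P_\theta^2\rangle d\phi^2+\delta^2H)$.

For $u_N$ write $b\cdot\mathrm{II}=d\phi\,\omega$, and choose a periodic 1-form $X$ with
$$2X_\theta=2P\omega-(P_\theta^2-\langle P_\theta^2\rangle)d\phi.$$
Put $\tilde u=u_N+N^{-2}Pb+N^{-3}X^\sharp$, evaluated at $\theta=N\phi$. The metric increases by
$$N^{-2}\big(-2P\,d\phi\,\omega+P_\theta^2d\phi^2+2\,d\phi\,X_\theta\big)+O(N^{-3}).$$
Thus $g-d\tilde u\cdot d\tilde u=N^{-2}(\delta^2H+e)$ with $\|e\|_r=O(1/N)$.

Also $\mathrm{II}_{\tilde u}=\mathrm{II}_u+\beta b\,d\phi^2+o(1)$, and $d\phi$ is good for this form wherever $\beta\ne0$. So $\tilde u$ obeys a bound independent of $N$ and $\delta$, with $\rho=1/N$. Apply part (a) of the correction lemma. ∎

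**Boxes.** A ripple has mean zero, but we can confine all its variation to a set which is easy to avoid. Take coordinates $(\phi,y)$, and a finite partition of unity $\psi_i(y)$ on the range of interest, with supports in small cubes. Choose functions $k_i(\theta)$ of mean $1$, supported in disjoint closed arcs. Put
$$\gamma(y,\theta)=1-\sum\psi_i(y)k_i(\theta).$$
This has mean zero. For large $N$, we have $\gamma(y,N\phi)=1$ except on finitely many *disjoint* small boxes, each the product of an interval and a cube.

A closed nowhere dense set can be pushed off these boxes by a $C^0$-small isotopy. In each box, choose a point not in the set and expand a neighbourhood of that point over the box.

Now choose linear coordinates in the chart of the stretching lemma with $x_1=\phi$. Choose linear functions $\eta_1=x_1,\eta_2,\dots,\eta_p$ of $x_1,\dots,x_{n-1}$ whose squares form a basis for the quadratic forms in these variables. Given an orthonormal normal frame $\nu_0,\dots,\nu_p$ near $B$, put
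$$Q=\sum_{j=1}^p\nu_j\,d\eta_j^2.$$
This form is flat, and $dx_n$ is good for it.

**Taming lemma.** *Let $u$ be anchored and let $\varepsilon>0$. For every large $\Lambda$ there are a map $u'$ inducing the same metric as $u$, and a ball $B'$, such that:*

(1) *$u'$ is as close as we wish to $u$ in $C^1$, and $B'$ is obtained from $B$ by an isotopy which is as small as we wish in $C^0$;*

(2) *$|\mathrm{II}_{u'}/\Lambda-Q|<\varepsilon$ on $\partial B'$;*

(3) *$u'$ has an anchor for which $dx_n$ is good at all points of $\partial B'$.*

**Proof.** Let $R=R(\mathrm{II}_u)$ and let $F_t$ be an anchor. The flat regular forms make up a fibre bundle over $M$ with connected fibre. So $F_0$ can be deformed, through flat regular fields $G_\sigma$, to a field $G_1$ equal to $Q$ near $B$. For small $m$, the lifting lemma extends $G_\sigma$ to a family $G_{\sigma,m}$ with curvature $mR$. Put
$$F=\Lambda G_{1,\Lambda^{-2}}.$$
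This field has curvature $R$. Shrinking $m$ from $\Lambda^{-2}$ to $0$ in $\Lambda G_{1,m}$ joins it to a flat field, and near $B$ this whole path stays close to $Q$ after division by $\Lambda$.

The field $\mathrm{II}_u$ is joined to $F$ through regular fields of curvature $R$. Follow $m(t)^{-1/2}F_t$ down to a small value of $t$. Pass to the nearby field $m(t)^{-1/2}G_{0,m(t)}$. Then vary $\sigma$ and $m$ in $m^{-1/2}G_{\sigma,m}$. By the moving lemma, finitely many moves take $\mathrm{II}_u$ to $F$.

Let $v$ be a map inducing the given metric, and let $S$ be a closed hypersurface. Say that $(v,S)$ *follows* a field $G$ to within $\varepsilon_1$ if $\mathrm{II}_v$ is joined to $G$ by a homotopy of regular fields of curvature $R$ which, over $S$, stays within $\varepsilon_1$ of $G$. Clearly $(u,\partial B)$ follows $\mathrm{II}_u$ exactly.

Consider a move $G'=G+c\,b\,d\phi^2$, and suppose that $(v,S)$ follows $G$ closely enough. We claim that, after arbitrarily small changes of the kinds allowed in (1), it follows $G'$ to any prescribed accuracy.

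Choose a bump function $\chi$, equal to $1$ near $S$ and supported where the given homotopy is close to $G$. Apply the ripple lemma to $v$ with $\beta=\chi c\gamma$. Push $S$ off the boxes to a hypersurface $S'$, keeping it inside $\{\chi=1\}$. The new second fundamental form is as close as we wish to
$$\mathrm{II}_v+\chi c\gamma\,b\,d\phi^2,$$
which ranges over a compact set of regular forms independent of $N$.

Join this field to $G'$ in three stages. First deform $\gamma$ linearly to $1$. Next run the given homotopy, applying the move with coefficient $\chi c$ throughout. Last deform $\chi$ linearly to $1$. The first and last stages are stationary over $S'$, and the middle stage stays close to $G'$ there. This proves the claim.

Apply the claim to each move in turn, choosing the accuracies backwards from the last. We obtain a pair $(u',\partial B')$ which follows $F$ as closely as we wish. This gives (1) and (2). For (3), compose the homotopy to $F$ with the path from $F$ to a flat field found above. ∎

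### The model

The model is a stack of $p$ ripples, one for each $\eta_j$. Each lies in a plane which turns with the earlier ripples. We use Kuiper's profile [10]. Put $J(\alpha)=\langle\cos(\alpha\sin\theta)\rangle$, a Bessel function, and let $\alpha_0$ be its first positive zero. For $0\le\alpha\le\alpha_0$, let $f_1,f_2$ be the periodic functions of mean zero with
$$f_1''=\cos(\alpha\sin\theta)-J(\alpha),\qquad f_2''=\sin(\alpha\sin\theta).$$
Put $c(\alpha)=\langle f_1'^2+f_2'^2\rangle$, so that $c(0)=0$ and $c(\alpha_0)>0$.

Given a small $\epsilon>0$, define frequencies by
$$\omega_p=1,\qquad\omega_{j-1}=\epsilon\,\omega_j^3,$$
and put $\theta_j=\omega_j\eta_j$. Regard $\nu_0,\dots,\nu_p$ for the moment as a fixed basis of $\mathbb R^{p+1}$. Starting from $n_0=\nu_0$, define
$$\beta_j=\cos(\alpha\sin\theta_j)\,\nu_j+\sin(\alpha\sin\theta_j)\,n_{j-1},$$
$$n_j=-\sin(\alpha\sin\theta_j)\,\nu_j+\cos(\alpha\sin\theta_j)\,n_{j-1}.$$
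Then $\beta_1,\dots,\beta_j,n_j,\nu_{j+1},\dots,\nu_p$ is an orthonormal basis for each $j$. Put
$$v_j=\omega_j^{-2}\big(f_1(\theta_j)\nu_j+f_2(\theta_j)n_{j-1}\big),\qquad V=\sum v_j,\qquad h_\alpha=c(\alpha)\sum\omega_j^{-2}d\eta_j^2.$$

We claim that there is a 1-form $X$ on $\mathbb R^n$ such that
$$J(\alpha)Q+\partial^2V=\sum\beta_j\,d\eta_j^2+O(\epsilon),\tag{5}$$
$$2\,\mathrm{sym}\,\partial X+dV\cdot dV-2J(\alpha)\,Q\cdot V=h_\alpha+O(\epsilon).\tag{6}$$
Here $O(\epsilon)$ is meant in each $C^k$. Both $V$ and $X$ are smooth in $\alpha$, are bounded with all their derivatives, and vanish when $\alpha=0$.

Differentiating $n_{j-1}$ produces a factor $O(\omega_{j-1})$. Hence
$$\partial^2v_j=(\beta_j-J\nu_j)d\eta_j^2+O(\epsilon\omega_j^2),$$
which gives (5).

For (6), work modulo symmetrised derivatives of bounded 1-forms. For $i<j$ we have $2dv_i\cdot dv_j\equiv-2v_j\cdot\partial^2v_i$. So $dV\cdot dV-2JQ\cdot V$ is congruent to
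$$\sum_j\Big(dv_j\cdot dv_j-2v_j\cdot\Big(JQ+\sum_{i<j}\partial^2v_i\Big)\Big).$$
Now $v_j=O(\omega_j^{-2})$, and $v_j$ is orthogonal to $\beta_i$ for $i<j$ and to $\nu_i$ for $i>j$. So the $j$th term is
$$\omega_j^{-2}\big(f_1'^2+f_2'^2-2Jf_1\big)(\theta_j)\,d\eta_j^2+O(\epsilon).$$
A periodic function of $\theta_j$ times $d\eta_j^2$ is congruent to its mean times $d\eta_j^2$. This proves (6).

Note that the right side of (5) is bounded in each $C^k$, independently of $\epsilon$.

**Proof of the stretching lemma.** We first choose the constants which must not depend on $u$.

Let $\mathcal B$ be the following bound, over a ball slightly larger than $B$. Its triples have induced metric between $g_-/2$ and $2g_+$. Their forms lie within a small fixed distance of the orbit of $Q$ under $O(p+1)$, so that $dx_n$ is good for them. Its constant exceeds, with room to spare, the $C^r$ norms of the right side of (5).

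Take $\delta$ from the correction lemma, with $k=2$. Then take $\epsilon$ so small that the errors in (5) and (6) are much less than $\delta^3$ in $C^r$. Put
$$h=h_{\alpha_0}+\delta^2H.$$
For small $\delta$ and $\epsilon$, a positive multiple of $h$ is as close as we wish to $d\eta_1^2=d\phi^2$. This is enough, since the multiple can be absorbed into $a$. Finally choose $a_0$ and $\varepsilon_1$ sufficiently small in terms of these data.

Now let $u$ and $a$ be given. Apply the taming lemma with accuracy $\varepsilon_1$, and call the result $u$ again. We take $\Lambda\ge2$ large compared with the Christoffel symbols of $g$, and we keep the support of $a$ inside $B'$.

Choose a thin two-sided collar of $\partial B'$, missing the support of $a$, on which (2) and (3) of the taming lemma hold. Put $W_0=B'$, and let $W$ be $B'$ together with half of the outer side of the collar. Choose a function $\alpha$ with values in $[0,\alpha_0]$ which vanishes outside $B'$ and equals $\alpha_0$ on the part of $B'$ not in the collar. Put
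$$\sigma=\frac{\Lambda}{J(\alpha)+\varepsilon_2},\qquad\rho=\frac\sigma N+a.$$
If $\varepsilon_2$ is small enough, depending on $u$, then
$$\big|\mathrm{II}_u/(N\rho)-J(\alpha)Q\big|<3\varepsilon_1\quad\text{on }W.\tag{7}$$
On the collar this follows from the taming lemma. On the rest of $W$ we have $J(\alpha)=0$ and $N\rho\ge\Lambda/\varepsilon_2$.

Since $a\ge0$ we have $|\nabla a|\lesssim\sqrt a$, while $N\rho\ge1+Na$. It follows that
$$N^{-i}|\nabla^i\rho|/\rho\to0\quad\text{uniformly as }N\to\infty,\text{ for each }i\ge1.\tag{8}$$

Off $W$, the function $N\rho$ is a constant independent of $N$. So there is a bound $\mathcal B'$, containing $\mathcal B$, which is obeyed off $W$ by all maps near $u$, for large $N$. Take $\kappa$ from part (b) of the correction lemma, with $\varepsilon$ very small.

The tensor $(\rho^2-a^2)(h_\alpha+\kappa H)$ tends to $0$ in $C^\infty$. So there are maps $u_N\to u$ inducing
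$$g-(\rho^2-a^2)(h_\alpha+\kappa H).$$
Interpret $V$ by means of the normal frame of $u_N$, take $\alpha=\alpha(x)$, and put
$$\tilde u=u_N+N^{-1}\big(\rho V(Nx)+\rho^2X(Nx)^\sharp\big).$$
This equals $u_N$ off $W_0$. By (8), the induced metric increases by
$$\rho^2\Big(2\,\mathrm{sym}\,\partial X+dV\cdot dV-2V\cdot\frac{\mathrm{II}_u}{N\rho}+O(\rho)+o(1)\Big).$$
The error terms are measured in $\|\ \|_r$, and the constant in $O(\rho)$ depends on $\epsilon$ but not on $u$.

Now use (6) and (7), and note that $h_\alpha+\kappa H=h$ on the support of $a$. We obtain
$$g+a^2h-d\tilde u\cdot d\tilde u=\rho^2(\kappa H+e),$$
where $e$ is supported in $W_0$ and
$$\|e\|_r\le C\epsilon+C_\epsilon(\varepsilon_1+a_0)+o(1)<\delta^3.$$
In the same way, (5) and (7) show that $\tilde u$ obeys $\mathcal B$ on $W$. The tangential part of $\nabla^2u_N/(N\rho)$ is small there by the choice of $\Lambda$. The correction lemma now gives a map $u'$ inducing $g+a^2h$.

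It remains to anchor $u'$. Off $W$, it is as close as we wish to $u$ in $C^2$. So the anchor of $u$ can be adjusted to an anchor of $u'$ over $M\setminus W$. The covector $dx_n$ is good for this anchor along $\partial W$, and is good for $\mathrm{II}_{u'}$ throughout $\overline W$. The fibration in the lifting lemma extends the anchor over $W$.

Finally, $u'\to u$ uniformly as $N\to\infty$, and $|du'-du|_g\le C_\epsilon a_0+o(1)<\frac12$. The second estimate makes $u'$ injective on small balls, whose size depends only on $u$. Together with the first, it shows that $u'$ is an embedding for large $N$ if $u$ is. ∎

## 5 Flat forms and the Embedding Theorem

One algebraic fact is still needed, and it is here that $n$ must be large.

**Flat form lemma.** *If $n\ge16$, every Euclidean vector bundle $E$ of rank $p+1$ over $M$ carries a field of flat regular forms.*

**Proof.** Put $m=p+1-n$. By general position, $E=\mathbb R^m\oplus E_2$, where $E_2$ has rank $n$. Consider the flat form $F_1=\sum_{j=1}^m\nu_j\xi_j^2$ with values in $\mathbb R^m$, and an arbitrary form $F_2$ with values in $E_2$. We show that, for generic fields $\xi_j$ and $F_2$, the following hold at every point:

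(a) the curvature map on $\mathbb R^m$-valued forms is a submersion at $F_1$;

(b) $F_1\oplus F_2$ is regular.

This suffices. For small $t>0$, (a) provides $F_1'$ near $F_1$ with $R(F_1')=-t^2R(F_2)$. Then $F_1'\oplus tF_2$ is flat. It is regular because $F_1'\oplus F_2$ is, and rescaling components does not affect regularity.

At each point, the data for which (a) or (b) fails form an invariant algebraic set. By transversality it is enough to show that this set has codimension greater than $n$. We work over $\mathbb C$.

*Proof of* (a). Say that a collection of covectors $\xi_j$ *suffices* if there is no non-zero algebraic curvature tensor $K$ on $T^*$ with $K(\xi_j,\cdot,\xi_j,\cdot)=0$ for all $j$. This is equivalent to (a). We claim that, for $n\ge8$,
$$m_n=n(n+1)/2-6(n-8)$$
generic covectors suffice. The condition is Zariski open, so one example is enough. For $n=8$, take covectors whose squares span.

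For $n>8$, write $T^*=U\oplus\langle e\rangle$ and $U=\Omega\oplus Z$, with $\dim Z=6$. Let $\omega_1,\dots,\omega_{n-7}$ be a basis of $\Omega$. Take $m_{n-1}$ generic covectors in $U$, together with $e$ and the $e+\omega_i$. The total is $m_n$.

By induction $K$ vanishes on $U$, and we also have $K(e,\cdot,e,\cdot)=0$. The remaining components of $K$ are determined by
$$L(x,y;z)=K(x,e,y,z)+K(y,e,x,z)\qquad(x,y,z\in U).$$
This tensor is symmetric in $x,y$ and has cyclic sum zero.

The covectors $e+\omega_i$ give $L(\cdot,\cdot;\Omega)=0$. The cyclic identity then shows that $L(\Omega,\Omega;\cdot)=0$, and that $L(\omega_i,z;z')$ is antisymmetric in $z,z'\in Z$.

Each chosen $\xi\in U$ gives $L(\xi,\xi;\cdot)=0$. To force $L=0$, it would be enough to use $21$ covectors in $Z$ whose squares span, and the $5(n-7)$ covectors $\omega_i+z_k$ with $z_1,\dots,z_5\in Z$ independent. Hence $5n-14$ generic covectors in $U$ also force $L=0$. The inequality $m_{n-1}\ge5n-14$ reads $n^2-23n+136\ge0$, which always holds. This proves the claim.

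An irreducible subvariety of $(T^*)^m$ of codimension at most $n$ projects dominantly onto some $m-n$ of the factors. For $n\ge16$ we have $m-n\ge m_n$, since this reads $3n\ge47$. So such a subvariety contains tuples which suffice. This proves (a).

*Proof of* (b). We use the following elementary fact. If a matrix has constant rank along a submanifold, then its derivative along the submanifold pairs the kernel and the cokernel to zero.

Define the *defect* of a tuple of at most $m$ covectors to be the number of independent linear relations among the restrictions of the $\xi_j^2$ to a generic hyperplane $\ker\zeta$.

*Defect at least one has codimension at least $n-1$.* At a generic point of a component of this locus, take a relation $\sum_{j\in I}c_j\xi_j^2=0$ on $\ker\zeta$, with all $c_j\neq0$. Suppose that the restrictions of these $\xi_j$ span a space of dimension $d$. The relation exhibits a $d$-dimensional isotropic subspace of a non-degenerate form on $\mathbb C^I$, so $|I|\ge2d$.

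If $d<n-1$, then, since $\zeta$ is generic, the $\xi_j$ with $j\in I$ themselves span only $d$ dimensions. This has codimension $(|I|-d)(n-d)\ge n-1$.

If $d=n-1$, consider the $A\in S^2\ker\zeta$ annihilated by all the $\xi_j^2$. They form a space of dimension at least $p-m+1=n$. Each non-zero such $A$ gives a non-zero conormal $\dot\xi\mapsto\sum c_jA(\xi_j,\dot\xi_j)$ to the component. So the codimension is at least $n$.

*Defect at least two has codimension at least $n+1$.* Some $\xi_j^2$ is dependent on the other squares, and these others still have defect at least one. Given the others, $\xi_j$ is a common zero of a space of quadrics of dimension at least $p-m+2=n+1$. So many quadrics cannot have a common factor. Hence $\xi_j$ is confined to a set of codimension at least two, and the total codimension is at least $n+1$.

Now suppose that the non-regular data have a component of codimension at most $n$. Let $F=F_1\oplus F_2$ be a generic point of it. The defect $i$ of its tuple $(\xi_j)$ is $0$ or $1$. Consider the fibre of the component over this tuple, in the space of forms $F_2$. It has codimension at most $n$ if $i=0$, and at most $1$ if $i=1$.

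For generic $\zeta$, the restriction of $F$ to $S^2\ker\zeta$ has a non-zero kernel, and a cokernel of dimension at least two. The projection of this cokernel to $E_2$ has dimension at least $2-i$. If $\nu$ lies in this projection and $A$ lies in the kernel, then $\nu\otimes A$ is conormal to the fibre.

Let $\mathcal A$ be the span of all these kernels, as $\zeta$ varies, and put $d=\dim\mathcal A$. We have found $(2-i)d$ independent conormals, so $d\le n/2$ in both cases.

Every generic $\zeta$ is killed by a non-zero element of $\mathcal A$. Counting the pairs $([A],\zeta)$ with $A\zeta=0$, we find a non-zero $A\in\mathcal A$ whose kernel has dimension at least $n-d+1$. Thus $F(A)=0$ for some non-zero $A$ of rank at most $k=\lfloor n/2\rfloor-1$.

For fixed $A$, the condition $F(A)=0$ has codimension $p+1$. The tensors of rank at most $k$ form a projective variety of dimension $s-\binom{n-k+1}2-1$. So the component has codimension at least
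$$\binom{n-k+1}{2}-n+2,$$
which exceeds $n$ for $n\ge16$. This contradiction proves (b). ∎

**Proof of the Embedding Theorem.** Since $q\ge2n+1$, we may assume that the given strictly short map $f$ is an embedding. Let $F$ be a field of flat regular forms with values in its normal bundle. We first replace $f$ by a $C^1$-close anchored map. No metric has to be preserved during this step.

Triangulate $M$ so finely that each $n$-simplex $\Delta$ lies in a chart with a constant covector $\xi_\Delta$ which is good for $F$ near $\Delta$. Write $F-\mathrm{II}_f$ as a finite sum $\sum\beta_jd\phi_j^2$, where each $\beta_j$ is a normal field supported in a chart.

For each $j$ in turn, add a ripple $N_j^{-2}P(x,N_j\phi_j)$ with $P_{\theta\theta}=\beta_j\gamma$. Then push the $(n-1)$-skeleton off the boxes, keeping it in the region where the earlier ripples had their intended effect. With rapidly increasing $N_j$, we obtain a map $f_1$ which is $C^1$-close to $f$, and whose second fundamental form is as close as we wish to $F$ near the displaced skeleton.

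In each displaced simplex, consider the relation "the map is an immersion and $\xi_\Delta$ is good". It asks for $s$ particular first and second derivatives to be independent in $\mathbb R^{s+1}$. In a principal subspace of 2-jets, after a change of basis, at most one of these $s$ vectors varies. So the relation meets that subspace in everything, in nothing, or in the complement of a subspace of codimension two. It is therefore open and ample.

Gromov's convex integration theorem [4; 2.4.3], [15] applies to such a relation. It states that a formal solution lying over the 1-jet of a given map, and holonomic near a closed set, can be replaced by a genuine solution which is $C^1$-close to that map and agrees with it near the set. After a small adjustment near the skeleton, $F$ provides such a formal solution over $f_1$. We obtain a map $u_0$, equal to $f_1$ near the skeleton, for which $\xi_\Delta$ is good throughout each simplex $\Delta$.

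Near the skeleton, $\mathrm{II}_{u_0}$ is close to a flat form. So the lifting lemma gives a short anchor there, for which the relevant $\xi_\Delta$ remain good. The same lemma extends this anchor over each simplex. Thus $u_0$ is an anchored, strictly short embedding close to $f$.

Put $g_-=du_0\cdot du_0$ and $g_+=g$. Cover $M$ by finitely many coordinate balls. On each, choose $s$ linear functions $\phi_i$ whose squares $d\phi_i^2$ form a basis in which $g-g_-$ has positive coefficients. This remains true when each $d\phi_i^2$ is replaced by a sufficiently close tensor supplied by the stretching lemma. A partition of unity now gives a finite decomposition
$$g-g_-=\sum_ja_j^2h_j,$$
where each $h_j$ is one of these tensors and $a_j\ge0$ is supported inside the corresponding ball.

Divide each term into so many equal parts that their amplitudes are below the corresponding $a_0$. All the partial sums, added to $g_-$, lie between $g_-$ and $g_+$. Apply the stretching lemma once for each part, with uniform errors of small total sum. The last map is an embedding which induces $g$. ∎

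**Final remarks.** The proof establishes the following for every $n\ge2$. A strictly short immersion of a closed $n$-manifold in $\mathbb R^q$ is a uniform limit of smooth isometric immersions, provided that its normal bundle carries a field of flat regular forms. The dimensions $3\le n\le15$ would therefore follow from the flat form lemma in that range, with embeddings since $q\ge2n+1$. I have not proved this. Nor does the method decide whether $n(n+1)/2$ dimensions can suffice; for the local problem in that dimension, when $n=4$, see [11].

Several ingredients have earlier sources. Adding a metric one square at a time is due to Nash [12] and Kuiper [10]. Rippling orthogonally to second derivatives is the device used by Günther [7] for free maps. Perturbation theorems for maps which are not free were obtained by different means by Gromov [4; 2.3.8] and De Leo [1], and the correction lemma should be compared with the work on surfaces in [13]. The moving lemma is a parametric form of the orbit theorem [16]. Pushing a hypersurface off boxes is a relative of the rippling in [14] and of holonomic approximation [3].

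## References

[1] **R De Leo**, *Proof of a Gromov conjecture on the infinitesimal invertibility of the metric inducing operators*, arXiv:1711.01709

[2] **D Eisenbud**, *Commutative algebra with a view toward algebraic geometry*, Springer (1995)

[3] **Y Eliashberg, N Mishachev**, *Introduction to the h-principle*, Amer. Math. Soc. (2002)

[4] **M Gromov**, *Partial differential relations*, Springer (1986)

[5] **M Gromov**, *Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems*, Bull. Amer. Math. Soc. 54 (2017) 173–245

[6] **M Gromov, V A Rokhlin**, *Embeddings and immersions in Riemannian geometry*, Russian Math. Surveys 25:5 (1970) 1–57

[7] **M Günther**, *Isometric embeddings of Riemannian manifolds*, Proc. ICM Kyoto 1990, 1137–1143

[8] **M Janet**, *Sur la possibilité de plonger un espace riemannien donné dans un espace euclidien*, Ann. Soc. Polon. Math. 5 (1926) 38–43

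[9] **A Källén**, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16 (1978) 29–50

[10] **N H Kuiper**, *On $C^1$-isometric imbeddings I, II*, Indag. Math. 17 (1955) 545–556 and 683–689

[11] **Z Long**, *Smooth local isometric embeddings in dimension four*, arXiv:2611.10598

[12] **J Nash**, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954) 383–396; *The imbedding problem for Riemannian manifolds*, Ann. of Math. 63 (1956) 20–63

[13] **OpenAI**, *Smooth isometric immersions of closed surfaces into Euclidean four-space*, preprint (2026), github.com/openai/math

[14] **C Rourke, B Sanderson**, *The compression theorem II: directed embeddings*, Geom. Topol. 5 (2001) 431–440

[15] **D Spring**, *Convex integration theory*, Birkhäuser (1998)

[16] **H J Sussmann**, *Orbits of families of vector fields and integrability of distributions*, Trans. Amer. Math. Soc. 180 (1973) 171–188
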